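\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}

\title{The group of interval exchanges has no free subgroups and is not amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\maketitle

\begin{abstract}
It is shown that the group $\E$ of all interval exchange transformations contains no non-abelian free subgroup, which answers a question of Katok. Moreover, for each $k$, a single nontrivial word vanishes on all pairs of exchanges of at most $k$ intervals. It is also shown that $\E$ is not amenable.
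\end{abstract}

\section{Introduction}

A bijection of $[0,1)$ is an \emph{interval exchange transformation} (IET) if $[0,1)$ can be cut into finitely many half-open intervals, on each of which the map is a translation. These maps form a group $\E$. The orbits of a finitely generated subgroup of $\E$ grow polynomially, although the subgroup itself may grow exponentially \cite{DFG}. Much of the work on $\E$ has been directed at the two parts of the following question. The first is due to Katok, and the second appears in \cite{Cornulier}.

\begin{question}
Is there a non-abelian free subgroup in $\E$? Is $\E$ amenable?
\end{question}

Let $F$ denote the free group of rank two. Novak \cite{Novak} proved that $\langle r,g\rangle\not\cong F$ for every $g\in\E$ when $r$ is conjugate to a disjoint rotation map, that is, to a map which rotates each interval of a finite partition. Dahmani, Fujiwara and Guirardel \cite{DFG} showed that a topologically generic pair satisfies a relation, under an irreducibility assumption. Juschenko, Matte Bon, Monod and de la Salle \cite{JMMS} proved that a subgroup of $\E$ is amenable if its translation lengths generate a subgroup of $\mathbb R/\Z$ of rational rank at most two. Most recently, Gou\"ezel \cite{Gouezel} showed that Lebesgue almost every pair satisfies a relation. His proof uses rigidity and unique ergodicity of one of the maps, together with a Diophantine condition on the lengths. The main result below removes all of these hypotheses.

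\begin{theorem}\label{main}
Every homomorphism $F\to\E$ has nontrivial kernel. Thus $\E$ has no non-abelian free subgroup.
\end{theorem}

The relation can be chosen to depend only on the number of intervals.

\begin{corollary}\label{law}
For every $k$ there is a nontrivial $w_k\in F$ such that $w_k(f,g)=id$ whenever $f$ and $g$ each exchange at most $k$ intervals.
\end{corollary}

The dependence on $k$ is necessary, because $\E$ satisfies no law \cite{Novak}. The natural further strengthening of Theorem \ref{main} would be the amenability of $\E$. This turns out to be false.

\begin{theorem}\label{nonamenable}
The group $\E$ is not amenable. Hence it contains a finitely generated non-amenable group without non-abelian free subgroups.
\end{theorem}

As in \cite{Novak, DFG, Gouezel}, the proof of Theorem \ref{main} first finds a nontrivial word with small support. In those papers this word comes from a power of a generator that is close to the identity. Here it comes from counting. A word of length $n$ has only $O(n)$ discontinuities, and this leads to words of length about $n$ that fix most of a prescribed set of measure about $1/\log\log n$. An iteration of $b\mapsto bab^{-1}$, familiar from \cite{Jorgensen}, adds such a set to the fixed set of a given word. Each round at most squares the length, so the gains add up like the harmonic series. The last step shrinks a small support by commutators of conjugates. That idea appears in \cite{BBS} for permutation groups, and it is used for IETs in \cite{Gouezel}. Balanced trees of commutators are used as in \cite{KT}.

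The proof of Theorem \ref{nonamenable} is independent of the rest. It passes a two-coloring down through many scales in a nearly equivariant way. This general plan was suggested by Moore's work \cite{Moore} on Thompson's group and by OpenAI's recent proof that Thompson's group is not amenable; see the account in \cite{Juschenko}.

\begin{remark}
Theorem \ref{nonamenable} gives a negative answer to the question in \cite{JMMS} of whether all actions with polynomially growing Schreier graphs are extensively amenable, since a positive answer would make $\E$ amenable. Garban \cite{Garban} had conjectured that extensive amenability fails for the wobbling group of $\Z^d$ when $d\ge3$. The non-amenable group constructed below has very large rational rank, and the case of rank three is not decided here.
\end{remark}

\section{Proof of Theorem \ref{main}}

\subsection{Notation}

Fix an action of $F$ by IETs. It is not assumed to be faithful, and the words ``nontrivial'' and ``commute'' refer to $F$ itself. Write $|w|$ for word length, $B(n)$ for the ball of radius $n$, and $[a,b]=aba^{-1}b^{-1}$. The centralizer $Z(a)$ of a nontrivial $a\in F$ is the maximal cyclic subgroup containing $a$. It is malnormal: $cZ(a)c^{-1}\cap Z(a)=\{1\}$ for $c\notin Z(a)$. In particular,
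\begin{equation}\label{csa}
c\notin Z(a),\ i\neq0\quad\Longrightarrow\quad c^iac^{-i}\notin Z(a).
\end{equation}

Intervals have the form $[x,y)$, and a finite union of intervals is called \emph{elementary}. Lebesgue measure is denoted by $\lambda$. The support of $w$ is the complement of $\Fix w$; both sets are elementary. There is an integer $m\ge2$ such that the following hold for all $n\ge2$:
\begin{itemize}
\item[(i)] each $w\in B(n)$ has at most $mn$ discontinuities;
\item[(ii)] the translation lengths $wx-x$ of all $w\in B(n)$ lie in a set of size at most $n^m$, and their discontinuities lie in a set $P_n$ of size at most $n^m$.
\end{itemize}
Indeed, such a translation length is a sum of at most $n$ terms from a fixed finite set. A discontinuity differs by such a sum from a discontinuity of an element of $B(1)$.

\subsection{Construction of a word with small support}

\begin{proposition}\label{small}
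For every action of $F$ by IETs and every $\epsilon>0$, there is a nontrivial $a\in F$ with $\lambda(\supp a)<\epsilon$.
\end{proposition}

For a large integer $n$, set
\[ \ell=\lceil n^{3/2}\rceil,\qquad N=2^{\lceil\log_2\log\ell\rceil},\qquad R=\lceil100m\log N\rceil .\]
Thus $N\asymp\log n$ and $R\asymp\log\log n$. The first lemma produces a word that fixes most of a prescribed set.

\begin{lemma}\label{seed}
Let $n$ be large, and let $Y_1,\dots,Y_R$ be disjoint sets, each a union of at most $\ell/R$ intervals. Then for some $U\in\{Y_1,\dots,Y_R\}$, the set
\[ \{\,b\in B(2N^2\ell):\ \lambda(U\cap\supp b)\le4/N^2\,\} \]
is not contained in a cyclic subgroup.
\end{lemma}

\begin{proof}
Let $k=\lceil2m\ell/(RN)\rceil$, so that $kN\le3m\ell/R$. A word $w\in B(\ell)$ has at most $m\ell/R$ discontinuities in some $U=Y_r$. Then $U$ splits into at most $kN$ intervals on which $w$ is a translation. Their endpoints lie in $P_\ell\cup\partial U$, which has at most $\ell^{m+1}$ points. Group these intervals from left to right into sets $U_1,\dots,U_N$, each consisting of at most $k$ of them. Attach the following data to $w$.

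\begin{itemize}
\item[(a)] The sets $U,U_1,\dots,U_N$. There are at most $R\ell^{(m+1)N}=e^{o(\ell)}$ possibilities.

\item[(b)] For each $i$, the $2k$ endpoints of the intervals making up $wU_i$, listed in increasing order and rounded down to multiples of $1/(kN^5)$. Empty intervals are added if necessary. This list determines $wU_i$ up to measure $2/N^5$. The number of possibilities for all $N$ lists is at most
\[ \binom{kN^5+2k}{2k}^{N}\le(3N^5)^{2kN}\le\exp\Big(\frac{36m\ell\log N}{R}\Big)\le e^{0.36\ell}. \]
\end{itemize}

Since $|B(\ell)|\ge3^\ell$, there is a set $W\subset B(\ell)$ of at least $e^{0.73\ell}$ words with the same data. For each $i$, the restriction of a word in $W$ to $U_i$ is determined by $k$ endpoints and $k$ translation lengths. The number of such restrictions is at most $\ell^{3mk}\le e^{3mkN}=e^{o(\ell)}$. Hence some set $W_i\subset W$ of at least $2^\ell$ words has a common restriction to $U_i$.

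Choose $w_i\in W_i$, and put $\delta=4/N^5$. Every $b\in w_i^{-1}W_i$ fixes $U_i$ pointwise and satisfies $\lambda(bU_j\sd U_j)\le\delta$ for all $j$. These elements do not all lie in a cyclic subgroup, because such a subgroup has at most $4\ell+1$ elements in $B(2\ell)$.

Call $b$ \emph{good} for a set $I$ of $2^h$ indices if $|b|\le2\ell\cdot4^h$ and
\[ \lambda(bU_j\sd U_j)\le4^h\delta\ \text{ for all }j,\qquad \lambda(U_j\cap\supp b)\le4^h\delta\ \text{ for }j\in I. \]
The inverse of a good element is good. We claim that the elements good for $I$ never all lie in a cyclic subgroup. This was just proved for $h=0$.

For $h>0$, split $I$ into halves $I'$ and $I''$, and let $b$ and $c$ be good for $I'$ and $I''$, respectively. Then $[b,c]$ is good for $I$. The first two conditions are clear. For $j\in I'$, the inclusion $\supp[b,c]\subset\supp b\cup c\,(\supp b)$ gives
\[ \lambda(U_j\cap\supp[b,c])\le2\lambda(U_j\cap\supp b)+\lambda(cU_j\sd U_j)\le3\cdot4^{h-1}\delta, \]
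and the case $j\in I''$ is symmetric. Given a maximal cyclic subgroup $Z$, the inductive hypothesis allows us to take $b\notin Z$ and $c\notin Z(b)$. The good elements $[b,c]$ and $[b^{-1},c]=b^{-1}[b,c]^{-1}b$ are then nontrivial. By malnormality they are not both in $Z$, which proves the claim.

The lemma is the case $2^h=N$, since $N\cdot N^2\delta=4/N^2$.
\end{proof}

The second lemma merges two fixed sets, provided that one of them contains long orbit segments of the other word.

\begin{lemma}\label{merge}
Let $a,b\in B(L)$ be non-commuting, and let $q\ge2$ be an integer. Put
\[ G_t=\{x:\ a^jx\in\Fix b\ \text{ for all }|j|\le t\}. \]
Then there is a nontrivial $a'$ with $|a'|\le(4q)^{2q^2+1}L$ and
\[ \lambda(\supp a')\le\lambda(\supp a\setminus G_{5q^3})+1/q. \]
\end{lemma}

\begin{proof}
Let $V=\Fix a$ and $b_0=bab^{-1}$. Given $b_k$, put $E_k=V\cap\supp b_k$, and stop if $\lambda(E_k)\le1/q$. Otherwise the $2q$ sets $b_k^iE_k$, $0\le i<2q$, have total measure greater than $2$. The measures of their pairwise intersections therefore sum to more than $1$. So there is $0<i<2q$ with $\lambda(E_k\cap b_k^iE_k)\ge1/(2q^2)$. Define
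\[ b_{k+1}=b_k^i\,a\,b_k^{-i}. \]
The fixed set of $b_{k+1}$ is $b_k^iV=(V\setminus E_k)\cup b_k^iE_k$. Hence $\lambda(E_{k+1})\le\lambda(E_k)-1/(2q^2)$, and the process stops at some $k\le2q^2$.

The map $b_0$ agrees with $a$ on $G_1$. Suppose that $b_k$ agrees with $a$ on $G_t$, and let $x\in G_{t+i}$. All the points $a^jx$ with $|j|\le i$ lie in $G_t$, so $b_k^{-i}x=a^{-i}x$ and $b_k^i(a^{1-i}x)=ax$. Thus $b_{k+1}$ agrees with $a$ on $G_{t+i}$. It follows that the final $b_k$ agrees with $a$ on $G_{5q^3}$.

Put $a'=a^{-1}b_k$. It fixes $G_{5q^3}$ and $V\setminus E_k$. It is nontrivial, since no $b_k$ commutes with $a$, by \eqref{csa}. The length bound follows from $|b_0|\le3L$ and $|b_{k+1}|\le4q\max(|b_k|,L)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Let $\sigma(n)$ be the minimum of $\lambda(\supp a)$ over nontrivial $a\in B(n)$, and suppose that $\sigma(n)\ge\epsilon$ for all $n$. Fix a large $n$ and a word $a$ attaining $\sigma(n)$.

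We first cut $\supp a$ into nearly invariant pieces. For $0\le t\le1$, let
\[ O_t=\supp a\ \cap\bigcup_{0\le j<N^2}a^j[0,t),\qquad D_j=a^j[0,t)\setminus\bigcup_{0\le i<j}a^i[0,t). \]
The sets $D_j$ are disjoint and $D_{j+1}\subset aD_j$, so $\lambda(D_{N^2})\le1/N^2$. As $aO_t\setminus O_t\subset D_{N^2}$, this gives $\lambda(aO_t\sd O_t)\le2/N^2$. The sets $O_t$ increase from $\emptyset$ to $\supp a$, and their measure is continuous in $t$. Taking differences, we obtain a partition of $\supp a$ into sets $Y_1,\dots,Y_R$ with
\[ \lambda(Y_r)=\sigma(n)/R,\qquad \lambda(aY_r\sd Y_r)\le4/N^2. \]
By (i), each $Y_r$ is a union of $O(nN^4)$ intervals, which is fewer than $\ell/R$.

Lemma \ref{seed} now gives $U=Y_r$ and $b\in B(2N^2\ell)\setminus Z(a)$ with $\lambda(U\cap\supp b)\le4/N^2$. Apply Lemma \ref{merge} with $q=R^2$. Since $\lambda(U\setminus a^{-j}\Fix b)\le4(|j|+1)/N^2$, we have
\[ \lambda(U\setminus G_{5q^3})=O(R^{12}/N^2)\le1/R^2. \]
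Also $|a'|\le\exp(O(R^4\log R))\cdot2N^2\ell\le n^2$. Therefore, for large $n$,
\[ \sigma(n^2)\le\sigma(n)-\frac{\sigma(n)}R+\frac2{R^2}\le\sigma(n)-\frac{\epsilon}{2R}. \]
For $n=2^{2^j}$ we have $R\asymp j$. Since $\sum1/j$ diverges, this is a contradiction.
\end{proof}

\subsection{Construction of a relation}

A support of small Lebesgue measure may be large for another invariant measure. The next two lemmas deal with this.

\begin{lemma}\label{othermeasure}
Let $\nu$ be an $F$-invariant, finitely additive probability measure on the elementary sets, and let $\epsilon>0$. Then $\nu(\supp a)<\epsilon$ for some nontrivial $a$.
\end{lemma}

\begin{proof}
Put $\psi(x)=\nu([0,x))$ for $x\in[0,1]$. To $J=[x,y)$ associate the possibly empty interval $\widehat J=[\psi(x),\psi(y))$. This takes partitions of $[0,1)$ to partitions of $[0,1)$. If $w$ is a translation on $J$, then $\widehat J$ and $\widehat{wJ}$ have the same length, and we let $\widehat w$ translate the first onto the second. By the invariance of $\nu$, this definition is compatible with subdividing $J$. So $w\mapsto\widehat w$ is another action of $F$ by IETs.

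Suppose that $w$ translates $J$ by $t\ne0$ and that $\nu(J)>0$. If $\widehat w$ were the identity on $\widehat J$, then $\psi(z+t)=\psi(z)$ for all $z\in[x,y]$. Stepping across $J$ by $t$ and using the monotonicity of $\psi$, we would get $\psi(x)=\psi(y)$, which is false. Hence $\nu(\supp w)\le\lambda(\supp\widehat w)$, and Proposition \ref{small} applies to the new action.
\end{proof}

\begin{lemma}\label{pointwise}
For every $\epsilon>0$ there is a random nontrivial $a\in F$, taking finitely many values, such that $\mathbb P(x\in\supp a)<\epsilon$ for every $x\in[0,1)$.
\end{lemma}

\begin{proof}
Suppose not, and fix $n\ge2$. The supports of the elements of $B(3n)$ generate a finite partition. By the minimax theorem, there is a finitely supported probability measure $\mu$ on $[0,1)$ with $\mu(\supp a)\ge\epsilon$ for all nontrivial $a\in B(3n)$. Define
\[ A\theta=\frac15\sum_{s\in B(1)}s\theta,\qquad \nu_n=\frac1n\sum_{0\le t<n}A^t\mu. \]
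Since $w^{-1}\supp a=\supp(w^{-1}aw)$, we have $\nu_n(\supp a)\ge\epsilon$ for all nontrivial $a\in B(n)$.

Let $H$ denote Shannon entropy. For finitely supported $\theta$, the difference $H(A\theta)-H(\theta)$ is the mean of the relative entropies of the five measures $s\theta$ with respect to $A\theta$. Pinsker's inequality therefore gives
\[ \|s\theta-\theta\|_1^2\le20\,\big(H(A\theta)-H(\theta)\big),\qquad s\in B(1). \]
Sum this over $\theta=A^t\delta_x$ for $0\le t<n$, and note that $H(A^n\delta_x)\le m\log n$ by (ii). By convexity,
\[ \|s\nu_n-\nu_n\|_1\le(20m\log n/n)^{1/2}. \]
A cluster point of $(\nu_n)$, for pointwise convergence on elementary sets, is thus invariant. It gives mass at least $\epsilon$ to the support of every nontrivial word, contrary to Lemma \ref{othermeasure}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $a$ and $b$ be bijections, and put $X=\supp a\cap\supp b$. A direct check gives
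\[ \supp[a,b]\subset X\cup aX\cup bX. \]
Suppose that $a$ and $b$ are independent, and that each moves any given point with probability at most $\epsilon$. A given point $x$ then lies in each of these three sets with probability at most $\epsilon^2$. For instance, $x\in aX$ requires $x\in\supp a$ and $a^{-1}x\in\supp b$, and one conditions on $a$.

Let $a_0$ be given by Lemma \ref{pointwise} with $\epsilon=1/18$, and let $s_1,s_2$ generate $F$. Given $a_k$, take independent copies $a,b$ of it, and let $a_{k+1}$ be the first nontrivial element among
\[ [a,b],\qquad[a,s_1bs_1^{-1}],\qquad[a,s_2bs_2^{-1}]. \]
As in \cite{Gouezel}, one of these is nontrivial, since otherwise malnormality would put both $s_1$ and $s_2$ in $Z(a)$.

The numbers $\epsilon_k=\sup_x\mathbb P(x\in\supp a_k)$ satisfy $\epsilon_{k+1}\le9\epsilon_k^2$. Hence $\epsilon_k\le2^{-2^k}$. On the other hand, $|a_k|\le L_k:=8^kL_0$ for some constant $L_0\ge2$. An element of $B(L_k)$ that fixes each point of $P_{L_k}\cup\{0\}$ acts as the identity. So $a_k$ fails to act as the identity with probability at most $(L_k^m+1)2^{-2^k}$, which is less than $1$ for large $k$.
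\end{proof}

\section{Proof of Corollary \ref{law}}

Let $\Lambda$ be a totally ordered $\mathbb Q$-vector space, and let $L\in\Lambda$ be positive. Interval exchanges of $[0,L)\subset\Lambda$ are defined as in the real case, and they form a group $\E(\Lambda,L)$. We claim that $F$ does not embed in this group.

Suppose that it does. We may replace $\Lambda$ by the span of the lengths of the intervals exchanged by the two generators, and argue by induction on $\dim\Lambda$. Every element of $\Lambda$ is now bounded by a multiple of $L$. So there is a non-decreasing linear map $\psi\colon\Lambda\to\mathbb R$ with $\psi(L)=1$. Its kernel $\Lambda_0$ is convex and has smaller dimension. Applying $\psi$ to endpoints, as in Lemma \ref{othermeasure}, gives a homomorphism $F\to\E$. Its kernel $K$ is nontrivial by Theorem \ref{main}.

Let $u,v\in K$, and consider a coset of $\Lambda_0$ in $[0,L)$ that contains no endpoint of the intervals of $u$ or $v$. Both maps act on this coset as translations by elements of $\Lambda_0$, so they commute there. Hence $\supp[u,v]$ meets only finitely many cosets, and it is a finite union of intervals whose lengths lie in $\Lambda_0$.

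The subgroup $[K,K]$ is nontrivial and normal in $F$, so it is non-abelian. Choose two commutators of elements of $K$ that do not commute. They generate a copy of $F$, supported on finitely many intervals with lengths in $\Lambda_0$. Placing these intervals end to end embeds $F$ in some $\E(\Lambda_0,L')$. This contradicts the inductive hypothesis, and the claim follows.

Now fix $k$. Suppose that for every $n$, some pair of exchanges of at most $k$ intervals satisfies no nontrivial relation of length at most $n$. The ultraproduct of these pairs generates a copy of $F$ in $\E({}^*\mathbb R,1)$, where ${}^*\mathbb R$ is an ultrapower of $\mathbb R$. This is impossible. So for some $n$, each such pair satisfies one of the finitely many nontrivial words in $B(n)$. The normal closures of these words have nontrivial intersection, and any nontrivial element of the intersection serves as $w_k$. \qed

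\section{Proof of Theorem \ref{nonamenable}}

\subsection{Notation}

The notation of this section is independent of the preceding ones. Identify $[0,1)$ with $\mathbb T=\mathbb R/\Z$, and write $\|\cdot\|$ for the distance to $0$. For $x\in\Z^d$, let $|x|$ be the maximum norm, and put $Q_r=\{x\in\Z^d:|x|\le r\}$. Let $D\ge4$ be an absolute integer constant, to be specified in Lemma \ref{drift}. Fix $d$ and an injective homomorphism $\pi\colon\Z^d\to\mathbb T$ such that
\begin{equation}\label{dense}
\text{for all large $s$, every point of $\mathbb T$ is within $s^{-D}$ of $\pi(Q_s)$.}
\end{equation}

One may take $d=D+1$ and $\pi(x)=\sum_{i=1}^dx_i2^{i/(d+1)}$. Indeed, taking norms of algebraic integers shows that $\|\pi x\|\ge c|x|^{-d}$ for $x\neq0$ and some $c>0$. By the pigeonhole principle, for every integer $t\geq1$ there is then a vector $v\in Q_t$ with $\pi v\in[ct^{-d},t^{-d}]$. Subtract these vectors greedily from a given point, for $t=1,2,4,\dots$. Each is used a bounded number of times, so $\pi(Q_s)$ is $O(s^{-d})$-dense.

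Implied constants may depend on $d$ and $\pi$ unless they are called absolute. If $\rho\le r$ and $J$ is an arc of length at most $4/\rho$, then
\begin{equation}\label{arc}
|Q_r\cap\pi^{-1}J|=O(|Q_r|/\rho).
\end{equation}
To see this for large $\rho$, note that \eqref{dense} gives at least $\rho/10$ vectors $y\in Q_\rho$ for which the arcs $J+\pi y$ are disjoint. The corresponding translates of $Q_r\cap\pi^{-1}J$ are disjoint subsets of $Q_{2r}$.

Let $\Omega$ be the set of indicator functions of elementary sets of measure $1/2$. The group $\E$ acts on $\Omega$ by $g\omega=\omega\circ g^{-1}$. A \emph{rule of range $w$} is a function $u\colon\Omega\to[0,1]$ that depends only on the restriction of $\omega$ to $[-w,w)$. It is a \emph{left} rule if it depends only on $[-w,0)$, a \emph{right} rule if it depends only on $[0,w)$, and \emph{binary} if its values are $0$ and $1$. For $x\in\Z^d$, put
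\[ (\tau_xu)(\omega)=u\big(\omega(\,\cdot+\pi x)\big). \]

An \emph{$r$-test} is a pair $\bu=(u^-,u^+)$ of a left and a right binary rule, both of range $r^{-D/4}$. Given $\omega$, let $p$ and $e$ be the means over $x\in Q_r$ of $\tau_xu^+(\omega)$ and of $|\tau_xu^+(\omega)-\tau_xu^-(\omega)|$. With $\eta=1/100$, define the \emph{score}
\[ \Phi_r(\bu,\omega)=\min\big\{\eta/2,\ \min(p,1-p,\eta)-2e\big\}. \]
It takes its maximal value $\eta/2$ whenever $\eta\le p\le1-\eta$ and $e\le\eta/4$. A positive score means that both colors occur, and that the two sides of a typical point of $\pi(Q_r)$ agree on its color.

\subsection{Passing to a smaller scale}

\begin{proposition}\label{descent}
Let $r$ be large, and let $\bu$ be an $r^2$-test. There is a family $\mathcal F=\mathcal F(r,\bu)$ of $r$-tests, with $\log|\mathcal F|=O(\log^2r)$, such that for every $\omega\in\Omega$,
\[ \max_{\bu'\in\mathcal F}\Phi_r(\bu',\omega)\ge\Phi_{r^2}(\bu,\omega)-O\big((\log r)^{-1/8}\big). \]
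\end{proposition}

Put $s=r^{1/2}$ and $w_0=s^{-D}$, so that $u^-$ and $u^+$ have range $w_0$. New binary rules are formed from old ones by three kinds of operation:
\begin{itemize}
\item[(1)] a Boolean function of two rules;
\item[(2)] a shift $u\mapsto\tau_xu$, with $x\in Q_{2r^2}$;
\item[(3)] $u\mapsto\mathbf 1[\frac1n\sum_{j=1}^n\tau_{jv}u>t]$, with $v\in Q_s$, $n\le r$ and $t\in\mathbb R$.
\end{itemize}
The \emph{cost} of a rule is the least number of operations needed to obtain it from $u^-$ and $u^+$. Let $\mathcal F$ consist of the $r$-tests whose two rules have cost at most $5\log_2r$. Each operation has $r^{O(1)}$ possible outcomes, so $\log|\mathcal F|=O(\log^2r)$.

Fix $\omega$. For the rest of this subsection, \emph{assume that no member of $\mathcal F$ has maximal score at $\omega$}, since otherwise there is nothing to prove. Write $\av u_c$ for the mean of $\tau_xu(\omega)$ over $x\in c+Q_r$. Moving $c$ by $y$ changes this mean by $O(|y|/r)$.

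By \eqref{dense}, for each $c\in\Z^d$ there is $c^*$ with $|c^*-c|\le s$ and $\|\pi c^*\|\le w_0$. Likewise, for $w_0\le w\le r^{-D/4}$ there is $v=v(w)\in Q_s$ with $\pi v\in[2w,4w]$. For a rule $u$ of range $w$, put
\[ A_nu=\frac1n\sum_{j=1}^n\tau_{jv}u. \]
Then $A_nu$ and $\tau_{c^*}A_nu$ are right rules of range $6nw$. Applying $\tau_{-(n+1)v}$ to either one gives a left rule of the same range. For a binary rule $z$, define
\[ \Delta_c(z)=\av{|\tau_{-(n+1)v}z-z|}_c+\frac1n\sum_{j=1}^n\av{|\tau_{-jv}z-z|}_c. \]

\begin{lemma}\label{concentration}
There is an absolute constant $C$ with the following property. Let $(\log r)^{-1/8}\le\gamma\le10^{-3}$ and $T=2^{C\gamma^{-4}}$. Let $u_1,\dots,u_4$ be binary rules of cost at most $4\log_2r$ and range $w$, where $w_0\le w\le r^{-D/4}/(6T)$. Let $c_1,\dots,c_4\in Q_{r^2}$. Then there are $n\le T$, numbers $t_i\in[0,1]$, and rules
\[ z_i=\mathbf 1[\,t_i^-<A_nu_i\le t_i^+\,],\qquad t_i-\gamma<t_i^-<t_i<t_i^+<t_i+\gamma, \]
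such that $\av{z_i}_{c_i}\ge1-3\eta$ and $\Delta_{c_i}(z_i)\le4\gamma$.
\end{lemma}

\begin{proof}
Let $f_i\in\ell^2(\Z^d)$ equal $\tau_xu_i(\omega)$ for $x\in c_i+Q_r$, and vanish elsewhere. For $|j|\le2n$, the operator $(\tau_{jv}-1)A_n$ on $\ell^2(\Z^d)$ is a Fourier multiplier. At the frequency $\theta\in\mathbb T^d$, it is bounded by an absolute constant times $\min(n\xi,1/(n\xi))$, where $\xi=\|v\cdot\theta\|$. The sum of the squares of these bounds over $n=1,2,4,\dots$ is bounded by an absolute constant.

Hence, if $C$ is large enough, there is a power of two $n\le T$ such that
\[ \|(\tau_{jv}-1)A_nf_i\|_2^2\le\tfrac14\gamma^4|Q_r|\qquad\text{for all $i$ and all $|j|\le2n$.} \]
Since $T=r^{o(1)}$, the truncation of $f_i$ affects only a proportion $O(ns/r)=o(\gamma^2)$ of the cube. By the Cauchy--Schwarz inequality,
\begin{equation}\label{plateau}
\av{|\tau_{jv}A_nu_i-A_nu_i|}_{c_i}\le\gamma^2\qquad(|j|\le2n).
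\end{equation}

Let $t_i$ be a median of $A_nu_i$ on $c_i+Q_r$, and put $y_t=\mathbf 1[A_nu_i>t]$. By \eqref{plateau}, $\int\Delta_{c_i}(y_t)\,dt\le2\gamma^2$. So there are $t_i^-\in(t_i-\gamma,t_i)$ and $t_i^+\in(t_i,t_i+\gamma)$ at which $\Delta_{c_i}(y_t)\le2\gamma$. For either of these values of $t$, the test
\[ \big(\tau_{c_i^*-(n+1)v}\,y_t,\ \tau_{c_i^*}\,y_t\big) \]
belongs to $\mathcal F$. It has $e\le2\gamma+o(1)\le\eta/4$ and $p=\av{y_t}_{c_i}+o(1)$. Its score is not maximal, so $p<\eta$ or $p>1-\eta$. Since $t_i$ is a median, the first alternative holds for $t_i^+$ and the second for $t_i^-$. Thus $z_i=y_{t_i^-}-y_{t_i^+}$ has the required properties.
\end{proof}

The next lemma is the reason for taking $d$ large.

\begin{lemma}\label{drift}
Let $u$ be a binary rule of cost at most $\log_2r$ and range $rw_0$. Then $\av u_c-\av u_{c'}<1/4$ for all $c,c'\in Q_{r^2}$.
\end{lemma}

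\begin{proof}
Suppose that the difference is at least $1/4$. Replacing $c$ or $c'$ by a lattice point nearest to their midpoint gives $c_1,c_2\in Q_{r^2}$ with
\[ |c_1-c_2|\le\lceil|c-c'|/2\rceil,\qquad\av u_{c_1}-\av u_{c_2}\ge1/8. \]
Apply Lemma \ref{concentration} to $u$ at these two centers with $\gamma=10^{-3}$. The corresponding value $T_0$ of $T$ is an absolute constant. Each $t_i$ is within $3\eta+\gamma+o(1)$ of $\av u_{c_i}$, so $t_1-t_2>2\gamma$. The rule $u'=\mathbf 1[A_nu>(t_1+t_2)/2]$ therefore satisfies
\[ \av{u'}_{c_1}-\av{u'}_{c_2}\ge1-6\eta\ge1/4. \]

This step halves the distance between the centers, adds one to the cost, and multiplies the range by at most $6T_0$. Repeat it. After at most $3\log_2r$ steps the centers are at distance at most $1$. The two means then differ by $O(1/r)$, which is a contradiction.

It remains to check that Lemma \ref{concentration} applies throughout. The cost stays at most $4\log_2r$, and the range, including that of the last rule, stays at most $r^{1+3\log_2(6T_0)-D/2}$. This is at most $r^{-D/4}$ if we fix
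\[ D=\lceil4+12\log_2(6T_0)\rceil. \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{descent}]
Let $p$ and $e$ be the two means in the definition of $\Phi_{r^2}(\bu,\omega)$. Interchanging the values $0$ and $1$ if necessary, assume that $p\le1/2$. Put $\theta_1=|u^+-u^-|$ and $\theta_2=1-u^+$. Averaging over centers in $Q_{r^2}$ gives $c_1,c_2,c_3\in Q_{r^2}$ with
\[ \av{\theta_1}_{c_1}\le e+O(1/r),\qquad\av{\theta_2}_{c_2}\le1-p+O(1/r),\qquad\av{u^+}_{c_3}\le\tfrac12+O(1/r). \]
By Lemma \ref{drift}, $\av{u^+}_0\le3/4+o(1)$.

Apply Lemma \ref{concentration} with $\gamma=(\log r)^{-1/8}$ and $w=w_0$, to the rules $\theta_i$ at the centers $0$ and $c_i$, for $i=1,2$. This gives one value of $n$, together with $t_i,z_i$ for the center $0$ and $t_i',z_i'$ for the center $c_i$. We have $t_i\le t_i'+2\gamma$, since otherwise the rule $\mathbf 1[A_n\theta_i>(t_i+t_i')/2]$ would contradict Lemma \ref{drift}. Define a right rule and a left rule by
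\[ z=z_1\cdot z_2\cdot\tau_{c_1^*}z_1'\cdot\tau_{c_2^*}z_2',\qquad z^-=\tau_{-(n+1)v}z. \]
Then $\av z_0\ge1-12\eta-o(1)$ and $\Delta_0(z)=O(\gamma)$. Wherever $z=1$,
\[ A_n\theta_i\le A_n\tau_{c_i^*}\theta_i+4\gamma. \]
For any rule $\theta$, a change of summation variable and the bound on $\Delta_0(z)$ give $\av{z\,A_n\theta}_0=\av{z\theta}_0+O(\gamma)$. Consequently,
\begin{equation}\label{transfer}
\av{z\theta_i}_0\le\av{z\,\tau_{c_i^*}\theta_i}_0+O(\gamma)\le\av{\theta_i}_{c_i}+O(\gamma).
\end{equation}

Now recolor the points where $z$ or $z^-$ vanishes, by setting
\[ \tilde u^+=\max(u^+,1-z),\qquad\tilde u^-=\max(u^-,1-z^-). \]
This test belongs to $\mathcal F$. It satisfies $1-\tilde u^+=z\theta_2$ and $|\tilde u^+-\tilde u^-|\le z\theta_1+|z-z^-|$. By \eqref{transfer}, its means $\tilde p$ and $\tilde e$ over $Q_r$ satisfy
\[ \tilde p\ge p-O(\gamma),\qquad\tilde e\le e+O(\gamma). \]
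Finally, $\tilde p\le3/4+12\eta+o(1)\le1-\eta$. Its score is therefore at least $\Phi_{r^2}(\bu,\omega)-O(\gamma)$.
\end{proof}

\subsection{Construction of a non-amenable subgroup}

Let $r_0$ be large. From now on, $o(1)$ denotes a quantity that tends to $0$ as $r_0\to\infty$, uniformly in all other choices. For $x,y\in Q_{r_0}$ with $\|\pi x-\pi y\|\ge2/r_0$, let $g_{x,y}\in\E$ swap the arcs $\pi x+[0,1/r_0)$ and $\pi y+[0,1/r_0)$ by translation, and fix all other points. Let $S$ be the finite set of these involutions. It will be shown that $\langle S\rangle$ is not amenable.

First, for all $g\in S$, all $r\ge r_0$ and every $r$-test $\bu$,
\begin{equation}\label{lipschitz}
|\Phi_r(\bu,g\omega)-\Phi_r(\bu,\omega)|=O\big(\min(1/r_0,\,r_0/r)\big)=O(r^{-1/2}).
\end{equation}
To prove this, let $u$ be a rule of range $1/r$, and let $g=g_{x,y}$. We have $\tau_cu(g\omega)=\tau_cu(\omega)$ unless $\pi c$ lies in one of two arcs of length at most $4/r_0$. By \eqref{arc}, this gives the bound $O(1/r_0)$. Next, $g$ lifts to an involution $\tilde g$ of $\Z^d$ that moves each point by $0$ or $\pm(y-x)$. We have $\tau_{\tilde gc}u(g\omega)=\tau_cu(\omega)$ unless $\pi c$ is within $1/r$ of one of the four endpoints of the swapped arcs. Since $|\tilde gQ_r\sd Q_r|=O(|Q_r|r_0/r)$, \eqref{arc} also gives the bound $O(r_0/r)$.

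Put $r_k=r_0^{2^k}$, and fix an integer $K\geq1$. For each $\omega$, random tests $\bu_K,\dots,\bu_0$ are chosen using exponential weights, as in \cite{MT}. Let $\bu_K$ be the test which reads off the left limit and the value of $\omega$ at $0$. Given $\bu_{k+1}$, choose $\bu_k\in\mathcal F(r_k,\bu_{k+1})$ with probability proportional to
\[ \exp\big(\beta_k\Phi_{r_k}(\bu_k,\omega)\big),\qquad\beta_k=\log^3r_k. \]
Let $\kappa_\omega$ be the law of $\bu_0$.

At each step, the expected score is within $\beta_k^{-1}\log|\mathcal F|=O(1/\log r_k)$ of the maximum over $\mathcal F$. Proposition \ref{descent} and summation over $k$ give
\begin{equation}\label{score}
\mathbb E\,\Phi_{r_0}(\bu_0,\omega)\ge\Phi_{r_K}(\bu_K,\omega)-o(1).
\end{equation}
The families $\mathcal F$ do not depend on $\omega$. So by \eqref{lipschitz}, replacing $\omega$ by $g\omega$ multiplies each transition probability by a factor $\exp(O(\beta_kr_k^{-1/2}))$. Hence
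\begin{equation}\label{equivariant}
\|\kappa_{g\omega}-\kappa_\omega\|_1=o(1)\qquad(g\in S).
\end{equation}

Suppose that $\langle S\rangle$ is amenable. Pushing a F\o lner set forward to $\Omega$ gives a finitely supported probability measure $\nu$ with $\|g\nu-\nu\|_1\le1/r_0$ for all $g\in S$. Each $\omega$ has finitely many jumps, and $\pi(Q_r)$ equidistributes in $\mathbb T$. We can therefore choose $K$ so large that $\Phi_{r_K}(\bu_K,\omega)=\eta/2$ for every $\omega$ in the support of $\nu$.

Choose $\omega$ with law $\nu$, and then $\bu=(u^-,u^+)$ with law $\kappa_\omega$. Let $p$ and $e$ be the means of this test over $Q_{r_0}$. Since $2p(1-p)\ge\min(p,1-p)$, inequality \eqref{score} gives
\begin{equation}\label{lower}
\mathbb E\,[\,2p(1-p)-2e\,]\ge\eta/2-o(1).
\end{equation}

On the other hand, let $g=g_{x,y}\in S$. By \eqref{equivariant}, the laws of $(\omega,\bu)$ and $(g\omega,\bu)$ differ by $o(1)$ in total variation. Because the two rules are one-sided and have range at most $1/r_0$,
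\[ \tau_xu^-(g\omega)=\tau_xu^-(\omega),\qquad\tau_xu^+(g\omega)=\tau_yu^+(\omega). \]
It follows that
\[ \mathbb P\big(\tau_yu^+(\omega)\ne\tau_xu^-(\omega)\big)\le\mathbb P\big(\tau_xu^+(\omega)\ne\tau_xu^-(\omega)\big)+o(1). \]
Average this over $x,y\in Q_{r_0}$. By \eqref{arc}, the pairs for which $g_{x,y}$ is undefined have proportion $o(1)$. The left side becomes at least $\mathbb E[2p(1-p)-e]$, and the right side becomes $\mathbb E\,e+o(1)$. Thus $\mathbb E[2p(1-p)-2e]\le o(1)$, which contradicts \eqref{lower} when $r_0$ is large.

Hence $\langle S\rangle$ is not amenable. It has no non-abelian free subgroup by Theorem \ref{main}, and this completes the proof of Theorem \ref{nonamenable}. \qed

\end{document}
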